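\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\diag}{\mathrm{diag}}
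\DeclareMathOperator{\HH}{\mathsf{HH}}
\DeclareMathOperator{\HC}{\mathsf{HC}}
\DeclareMathOperator{\CC}{\mathsf{CC}}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Mirror symmetry in genus one]{Mirror symmetry in genus one:\\ from categories to analytic torsion and curve counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ganatra, Perutz and Sheridan showed how the genus-zero curve counts of a Calabi--Yau manifold are encoded in its Fukaya category. We treat genus one. For every projective Calabi--Yau manifold, of any dimension, we prove that Costello's genus-one enumerative invariant of the derived category is the logarithmic derivative of the BCOV analytic torsion. Homological mirror symmetry therefore identifies the genus-one invariant of the Fukaya category with the holomorphic limit of the torsion of the mirror. As an application, the Fukaya category of the quintic threefold, and of each higher-dimensional Calabi--Yau hypersurface in projective space, computes the genus-one Gromov--Witten invariants in every degree. The main tool is a localization principle: the operations of the field theory that have a single input can be computed on the subcategories of complexes supported at a moving point.
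\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Standing notation}\label{subsec:setup}

On the $B$-side, a \emph{Calabi--Yau manifold} is a connected smooth projective complex variety of dimension $n\ge1$ with trivial canonical bundle. Let $\cY\to M$ be a polarized family of such manifolds over a smooth variety. Let $Y$ be a fibre, $\chi$ its Euler characteristic, and $\Omega$ a holomorphic volume form on it.

Each fibre carries the Ricci-flat K\"ahler metric in the class of the polarization. We write $\square=\db\db^*+\db^*\db$ for the Laplacian on the forms $A^{p,q}(Y)$, $G$ for its Green operator, and $\Str$ for the supertrace on $A^{\bullet,\bullet}(Y)$, with sign $(-1)^{p+q}$. Brackets are graded commutators.

Let $v$ be a holomorphic tangent vector to $M$ at $Y$, and let $\nu\in A^{0,1}(Y,T)$ be the harmonic form representing its Kodaira--Spencer class. We fix its sign by requiring that the Gauss--Manin connection $\nabla_v$ induce the contraction $\iota_\nu\colon H^{p,q}\to H^{p-1,q+1}$.

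On the $A$-side, $(X,\omega)$ is an integral symplectic Calabi--Yau manifold of real dimension $2n$. Its Fukaya category $\cF(X)$ is $\Z$-graded and linear over $\C(\!(Q)\!)$, as in \cite{GPS}. We adjoin a root of $Q$ when necessary.

\subsection{Enumerative mirror symmetry in genus one}\label{subsec:bcov}

The genus-one Gromov--Witten potential of $X$ is
\[
F_1^A=-\frac{\log Q}{24}\int_X c_{n-1}(X)\cup[\omega]+\sum_{d\ge1}N_{1,d}\,Q^d .
\]
Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} predicted that it is mirror to a spectral invariant, the \emph{BCOV torsion}
\[
\tau:=\prod_{p,q}\left({\det}'\,\square_{p,q}\right)^{(-1)^{p+q}pq}.
\]
Here $\det'$ is the zeta-regularized determinant. Up to a locally constant factor on $M$, this is the BCOV invariant of \cite{FLY,EFM21}.

To state the prediction, let $M$ be a curve with a puncture. We assume that the degeneration there is Hodge--Tate in the sense of \cite[\S2]{GPS}. In particular the monodromy is unipotent, and its weight filtration $W$ is opposite to the Hodge filtration. Each bundle $H^{p,q}$ then inherits a trivial connection from $\mathrm{Gr}^W$. Let $e_{p,q}$ be a flat generator of $\det H^{p,q}$. The \emph{holomorphic limit} $F_1^B$ of the torsion is defined, using $L^2$ norms, by
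\begin{equation}\label{eq:F1B}
dF_1^B=\frac{(-1)^n}{2}\,\partial\log\Big(\tau\cdot\|e_{n,0}\|^{-\chi/6}\prod_{p,q}\|e_{p,q}\|^{2(-1)^{p+q}p}\Big).
\end{equation}
The \emph{BCOV conjecture} says that $dF_1^A=\psi^*dF_1^B$, where $\psi$ is the mirror map. It is known for hypersurfaces in projective space, where the two sides have been computed separately: the $A$-side by Zinger \cite{Zin}, and the $B$-side by Fang--Lu--Yoshikawa \cite{FLY} and Eriksson--Freixas i Montplet--Mourougane \cite{EFM22}.

\subsection{Genus-one invariants from categories}

Kontsevich \cite{Kon} proposed that such identities should be consequences of an equivalence of categories. In genus zero this was carried out in \cite{GPS}, where the bridge between the two sides is the variation of Hodge structure on negative cyclic homology.

In higher genus the bridge should be the invariants of Costello \cite{Cos07,Cos09}. These were made explicit by C\u ald\u araru and Tu \cite{CT24}, and shown to be Morita invariant by Amorim and Tu \cite{AT}. They depend on a smooth and proper Calabi--Yau category $\cC$ and a splitting $s\colon\HH_\bullet(\cC)[\![u]\!]\to\HC^-_\bullet(\cC)$ of its Hodge filtration. We are concerned with the one-point invariant $\langle-\rangle^s_{1,1}$, which we recall in \S\ref{sec:torus}.

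Let $\one\in\HH_n(\cC)$ be the class of the Calabi--Yau structure. If $\cC$ varies in a family, with Getzler--Gauss--Manin connection $\nabla$, set
\[
x_v:=-u\nabla_v\one\bmod u\ \in\HH_{n-2}(\cC),\qquad \bF^s(v):=\langle x_v\rangle^s_{1,1}.
\]
The one-form $\bF^s$ plays the role of the differential of the genus-one potential. It does not change when the Calabi--Yau structure is rescaled.

For $\cC=\Perf(Y)$, the Hodge decomposition of $H^\bullet(Y;\C)$ provides a splitting, which we call $H$. The resulting invariants are expected to be those of BCOV (see \cite{Cos09} and \cite[\S1]{CT24}). Our main result proves this in genus one.

\begin{main}\label{thm:main}
For every family $\cY\to M$ as in \S\ref{subsec:setup}, the genus-one invariant of the derived categories of the fibres is
\[
\bF^H=\frac{(-1)^n}{2}\,\partial\log\tau .
\]
\end{main}

\begin{rmk}
The case $n=1$ is the theorem of C\u ald\u araru and Tu \cite{CT20}, who computed with an explicit $A_\infty$ model of the elliptic curve. Shen and Tu \cite{ST} have proved holomorphic anomaly equations for the categorical invariants. An equation of that kind can determine $\bF^H$ only up to a holomorphic one-form, and the curve counts depend on that one-form. The $B$-model invariants of \cite{CL,LW} are constructed by field theory, and are not a priori invariants of a category.
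\end{rmk}

\subsection{Comparison of invariants: algebro-geometric side}

The invariant $\langle-\rangle_{1,1}^s$ is an integral over $\overline{M}_{1,1}$. A neighbourhood of the cusp contributes a trace over the Hochschild complex. The rest of the moduli space contributes a sum over ribbon graphs, which involves all of the $A_\infty$ products of a generator. This second contribution is the obstacle to a direct computation.

We avoid computing with a generator. Every Hochschild class of $Y$ is an integral, over $y\in Y$, of chains on the subcategory of complexes supported at $y$. That subcategory is not smooth, but it is proper and Calabi--Yau, which is all that the ribbon graphs require. It sees only the formal neighbourhood of $y$. It follows that the ribbon graph sum is the integral of a universal polynomial in the curvature, and invariant theory shows that this polynomial is zero. What remains is the trace, regularized by a particular smoothing operator $S_\eps$, which we construct in \S\ref{subsec:smoothing}.

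\begin{main}\label{thm:alg}
For all small $\eps>0$,
\[
\bF^H(v)=-\frac{(-1)^n}{2}\Str\left(S_\eps\,\db^*G\,\partial\,\iota_\nu\right).
\]
\end{main}

\subsection{Comparison of invariants: analytic side}

The same piece of invariant theory shows that this regularization agrees with the one given by the heat kernel.

\begin{main}\label{thm:an}
For all small $\eps>0$,
\[
\Str\left(S_\eps\,\db^*G\,\partial\,\iota_\nu\right)=-\partial_v\log\tau .
\]
\end{main}

Theorem \ref{thm:main} follows by combining Theorems \ref{thm:alg} and \ref{thm:an}, which are proved in \S\ref{sec:proofs}.

\begin{rmk}
Several ingredients are classical. We use the formal geometry of Gelfand and Kazhdan \cite{GK}, in the K\"ahler form due to Kapranov \cite{Kap}. The operator $S_\eps$ is a Dolbeault version of the parametrix of Toledo and Tong \cite{TT}. Formal geometry and heat kernels were compared for traces of differential operators by Engeli and Felder \cite{EF}; we need a secondary comparison. The cancellation in Lemma \ref{lem:heat} is of the type familiar from the local index theorem \cite{BGV}. The variation of the torsion in \S\ref{subsec:var} goes back to \cite{BCOV}.
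\end{rmk}

\subsection{Homological mirror symmetry}

Let $\cY\to M$ be as in \S\ref{subsec:bcov}, and let $\widehat{\cY}$ be its restriction to the formal punctured disc. Following \cite{GPS}, we call $X$ and $\widehat\cY$ \emph{homologically mirror} if there is an isomorphism $\psi$ of formal punctured discs such that $\cF(X)$ is Morita equivalent to $\psi^*\Perf(\widehat\cY)$. In this situation the monodromy weight filtration of the Getzler--Gauss--Manin connection gives a splitting $W$. The one-form $\bF^W(\cF(X))$ is thus defined by the category $\cF(X)$ alone.

\begin{main}\label{thm:hms}
If $X$ and $\widehat\cY$ are homologically mirror, with mirror map $\psi$, then
\[
\bF^W(\cF(X))=\psi^*dF_1^B .
\]
In particular, the BCOV conjecture holds for this pair if and only if $\bF^W(\cF(X))=dF_1^A$.
\end{main}

The last identity is the genus-one case of the Kontsevich--Costello conjecture that the Fukaya category computes Gromov--Witten invariants. It is a statement about $X$ alone, and a Floer-theoretic approach to it is being developed by Hirschi and Hugtenburg \cite{HH}. By Theorem \ref{thm:hms}, it is the only remaining step from homological mirror symmetry to the BCOV conjecture.

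\subsection{Application: Calabi--Yau hypersurfaces in projective space}

Let $X_N\subset\C\mathbb{P}^{N-1}$ be the Fermat hypersurface of degree $N$, with $[\omega]$ the hyperplane class. Let $\cF(X_N)$ be the Fukaya category used in \cite{She15,GPS}.

\begin{main}\label{thm:quintic}
For every $N\ge5$ we have $\bF^W(\cF(X_N))=dF_1^A$. That is, the genus-one categorical invariant of $\cF(X_N)$ is the generating series of the genus-one Gromov--Witten invariants of $X_N$. For the quintic threefold,
\[
\bF^W(Q\partial_Q)=-\frac{25}{12}+\frac{2875}{12}\,Q+\frac{407125}{4}\,Q^2+\cdots .
\]
\end{main}

\begin{rmk}
To our knowledge, this is the first verification of the Kontsevich--Costello conjecture in positive genus for a compact Calabi--Yau threefold. It uses Zinger's theorem, so it is not a new computation of the numbers $N_{1,d}$. When $n\ge4$ the Gromov--Witten potentials of genus $g\ge2$ vanish for dimension reasons, so no further curve counts remain. When $n=3$ they do not vanish, and we prove nothing about them.
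\end{rmk}

\section{The genus-one invariant of a Calabi--Yau category}\label{sec:torus}

In this section we isolate the part of Costello's field theory that enters into $\langle-\rangle_{1,1}$. Complexes are graded cohomologically, and $R$ is a commutative $\C$-algebra.

\subsection{Definitions}\label{subsec:defs}

\begin{defn}
A \emph{torus datum} over $R$ consists of:
\begin{itemize}
\item an object $L$ of the derived $\infty$-category of $R$;
\item maps $B\colon L\to L$, $\Delta\colon L\to L\otimes L$ and $\kappa\colon L\otimes L\to R$, of degrees $-1$, $0$ and $2n$;
\item a null-homotopy $w$ of $\Phi(B)$, where for an operator $A$ on $L$ we put
\[
\Phi(A):=\tfrac1{24}\,\kappa\,\Delta\,A-\tfrac12\,\kappa\,(A\otimes1)\,\Delta .
\]
\end{itemize}
A morphism is a map $L\to L'$, together with homotopies making it commute with $B,\Delta,\kappa$, and a second-order homotopy relating $w$ to $w'$. Torus data form an $\infty$-category. A torus datum over a prestack is a compatible family of torus data over its $R$-points.
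\end{defn}

Let $\cA$ be a strictly unital cyclic $A_\infty$ category of dimension $n$, with finitely generated projective morphism spaces. Let $L=\CC_\bullet(\cA)[n]$ be its shifted Hochschild complex. Ribbon graph chains on the moduli spaces of surfaces with parametrized boundary and at least one input act on $L$ \cite{Cos07,KS,WW}. The rotating cylinder gives Connes' operator $B$. The cylinder with two inputs gives the Mukai pairing $\kappa$. The pair of pants with one input gives $\Delta$.

The moduli space of tori with one parametrized boundary circle is the classifying space of the braid group on three strands. Its rational homology has rank one in degree $1$ and vanishes in degree $2$. The maps $\kappa\Delta B$ and $\kappa(B\otimes1)\Delta$ are the actions of the Dehn twists about the boundary and about a non-separating curve. The first twist is $(ab)^6$, where $a$ and $b$ are conjugates of the second. Hence $\Phi(B)$ is the action of the boundary of a $2$-chain, which is unique up to boundaries. The action $w$ of this chain makes $L$ a torus datum.

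We use three standard properties of the ribbon graph formulae.
\begin{enumerate}
\item[(a)] They commute strictly with base change and with inclusions of full subcategories. (The surfaces have no free boundary, so every object that occurs comes from the input chain.)
\item[(b)] If the cyclic pairing is multiplied by $c$, then $B$ and $\kappa$ are unchanged, while $\Delta$ and $w$ are multiplied by $c^{-1}$.
\item[(c)] Let $\tr\colon\HH_{-n}(\cA)\to R$ be the Calabi--Yau trace. Under the isomorphism $\HH^\bullet(\cA)\cong H^\bullet(L^\vee)$, $\xi\mapsto\tr(\xi\cap-)$, the transpose of $\Delta$ is the cup product.
\end{enumerate}

Now suppose that $R$ is a field and that $\cA$ is smooth. Then $\kappa$ is non-degenerate on $H^\bullet(L)$, which becomes a Frobenius algebra. Its unit $\one$ is dual to $\tr$, and its product is $(\xi\cap\one)\cdot y=\xi\cap y$. For an even operator $A$ on $H^\bullet(L)$ we have
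\begin{equation}\label{eq:frob}
\kappa(A\otimes1)\Delta(x)=\Str_L\big(A\circ(x\cdot)\big),
\end{equation}
where $\Str_L$ has sign $(-1)^{n+k}$ on $\HH_k$.

A graded splitting $s$ lifts to a chain map $1+uh+\cdots$ from $(L[\![u]\!],d)$ to $(L[\![u]\!],d+uB)$. Thus $[d,h]=-B$, and $s$ determines $h$ up to a boundary. The genus-one invariant is the cocycle
\begin{equation}\label{eq:def}
\langle x\rangle^s_{1,1}=w(x)+\Phi(h)(x).
\end{equation}
This is the case $(g,n)=(1,1)$ of \cite[Theorem 1.1]{CT24}, explained in \cite[\S2]{CT24}. The terms $w(x)+\frac1{24}\kappa\Delta hx$ are the genus-one string vertex evaluated on $s(x)$, and the last term is the loop attached to the genus-zero vertex. Our signs are those of Gromov--Witten theory, in which $\langle u\one\rangle_{1,1}=\frac1{24}\Str_L(\mathrm{id})$.

The cocycle \eqref{eq:def} is the difference of two null-homotopies of $\Phi(B)$. Its class is therefore unchanged if we alter $B$, $\Delta$ or $\kappa$ by a homotopy and transport $w$ and $h$ along it. By (b), the one-form $\bF^s$ does not depend on the scale of the Calabi--Yau structure.

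\subsection{Change of splitting}

Let $s'=s\circ(1+ur+\cdots)$ be a second splitting. It replaces $h$ by $h+r$, so \eqref{eq:frob} gives
\begin{equation}\label{eq:change}
\langle x\rangle^{s'}_{1,1}-\langle x\rangle^{s}_{1,1}
=\tfrac1{24}\Str_L\big((rx)\cdot\big)-\tfrac12\Str_L\big(r\circ(x\cdot)\big).
\end{equation}

\subsection{Naturality}

We will apply the construction to families of categories with no preferred cyclic model. Call an $R$-linear category with finitely many objects \emph{tame} if:
\begin{itemize}
\item its morphism complexes are perfect, and have projective cohomology after reduction modulo some nilpotent ideal;
\item each object is non-zero in every fibre;
\item $\HH_k=0$ for $k<-n$.
\end{itemize}
The last condition holds for cyclic homology as well. So the space of degree $-n$ functionals on the cyclic complex is discrete, and a Calabi--Yau structure on a tame category is just a non-degenerate trace $\HH_{-n}\to R$.

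\begin{lem}\label{lem:nat}
The construction of \S\ref{subsec:defs} defines a functor of $\infty$-categories, from tame Calabi--Yau categories and inclusions of full subcategories to torus data. It is compatible with base change. The underlying triple $(L,B,\kappa)$ is the Hochschild complex with its usual circle operator and Mukai pairing.
\end{lem}

\begin{proof}
This is the Darboux theorem of \cite[\S10]{KS} and \cite[\S\S2--3]{AT}, applied with parameters. Fix $R$ and a set of objects, and let $R_k$ be the algebra of $R$-valued polynomial forms on the $k$-simplex. We define three simplicial groupoids.

A $k$-simplex of $Z_0$ is a strictly unital $R_k$-linear $A_\infty$ structure on a collection of finitely generated projective graded $R$-modules, with $\mu^1$ zero modulo a nilpotent ideal. A $k$-simplex of $Z_1$ has in addition a non-degenerate, closed, invariant, unital noncommutative two-form of degree $-n$. Finally, $Z_2\subset Z_1$ is the locus where the two-form is constant, that is, where the category is cyclic.

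By homological perturbation, the space of tame categories is a union of components of $Z_0$. The complex of closed two-forms is quasi-isomorphic to the dual of the cyclic complex. Unitality adds a trivialization of the trace on the cyclic complex of the span of the units. This is a contractible choice, because that complex lies in degrees $\le0$ and $n>0$. So the space of tame Calabi--Yau categories is a union of components of $Z_1$.

Since $\mu^1$ vanishes modulo a nilpotent ideal, the constant term of a non-degenerate two-form is strictly invertible. Moser's argument joins the form linearly to its constant term, and integrates the vector field dual to the primitive given by the Euler homotopy. This flow is a universal formula. It therefore commutes with the simplicial operators, with base change, and with restriction to a subset of the objects, and it is stationary on $Z_2$. It gives a natural deformation retraction of $Z_1$ onto $Z_2$.

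By (a), the ribbon graph formulae give a natural map from $Z_2$ to torus data. The formulae for $B$ and $\kappa$ do not involve the cyclic pairing. They are the usual ones \cite{She20}, defined on all of $Z_0$. This proves the last assertion.
\end{proof}

\section{Formal discs and the diagonal}\label{sec:formal}

\subsection{Universal forms}\label{subsec:univ}

Let $V=\C^n$, with coordinates $z^1,\dots,z^n$. The Lie algebra of formal divergence-free vector fields decomposes as
\[
\fs=V\oplus\mathfrak{sl}_n\oplus\fn,\qquad \fn\subset\prod_{k\ge2}\mathrm{Sym}^kV^*\otimes V .
\]
A \emph{formal disc} over $R$ is a topological $R$-algebra with a volume form, locally isomorphic to $R[\![z]\!]$ with $dz^1\cdots dz^n$. No origin is chosen, so an isomorphism may translate $z$ by a nilpotent. Let $\fB$ be the stack of formal discs.

An $R$-point of the de Rham space $Y_\dR$ is a point of $Y$ defined modulo a nilpotent ideal of $R$. Completing $Y_R$ along it gives a formal disc. So $\Omega$ determines a map $f\colon Y_\dR\to\fB$.

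We recall the dictionary of formal geometry \cite{GK,BK}. A quasi-coherent sheaf $E$ on $\fB$ is a Harish-Chandra module over $\fs$, and $f^*E$ is the associated $\mathcal{D}$-module on $Y$. The complex $\RHom(E,\cO)$ is the continuous Lie algebra complex $C^\bullet(\fs,SL_n;E^\vee)$. Choose volume-preserving coordinates at each point of $Y$, smoothly and up to linear transformations. This gives a flat $\fs$-valued connection form. The pull-back $f^*$ is computed by substituting that form into cochains, with values in the de Rham complex of $(f^*E)^\vee$.

We use K\"ahler normal coordinates. The Ricci-flat metric is real analytic. If $\Psi$ is a local potential, then for $y'$ near $y$ we put
\begin{equation}\label{eq:normal}
z^i(y,y')=g^{i\bar\jmath}(y)\big(\partial_{\bar\jmath}\Psi(y',\bar y)-\partial_{\bar\jmath}\Psi(y,\bar y)\big)\in T_y .
\end{equation}
This is holomorphic in $y'$. It preserves the volume form, because $\det(g_{i\bar\jmath})$ is a constant times the squared modulus of the coefficient of $\Omega$. Moving $y$ with $\bar y$ fixed changes $z$ by an affine map. So the $\fn$-component of the connection form has type $(0,1)$. It is Kapranov's series $\rho=\sum_{k\ge2}\rho_k$, where $\rho_k\in A^{0,1}(\mathrm{Sym}^kT^*\otimes T)$ is a multiple of the $(k-2)$nd holomorphic covariant derivative of the curvature \cite{Kap}.

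Let $J$ be the module of formal polyvector fields, and let $J^{(2)}=J\widehat\otimes J$. Let $\cU^\bullet(J)\subset C^\bullet(\fs,SL_n;J)$ be the subcomplex of cochains that are basic for the translations $V$, and define $\cU^\bullet(J^{(2)})$ in the same way. Both modules are cofree over the translations. Hence the inclusions are quasi-isomorphisms, and
\[
\cU^q(J)=\Hom_{SL_n}(\Lambda^q\fn,\Lambda^\bullet V),\qquad
\cU^q(J^{(2)})=\Hom_{SL_n}(\Lambda^q\fn,\Lambda^\bullet V\otimes J).
\]
We call their elements \emph{universal forms}.

Write $\PV(Y)=A^{0,\bullet}(Y,\Lambda^\bullet T)$. Let $\widehat{\PV}$ be the Dolbeault complex of $\Lambda^\bullet T\boxtimes\Lambda^\bullet T$ on the formal neighbourhood of the diagonal; its elements are $(0,\bullet)$-forms in $y$ and power series in $z$. On universal forms, $f^*$ is substitution of $\rho$:
\[
\cU(J)\to\PV(Y),\qquad \cU(J^{(2)})\to\widehat{\PV}.
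\]
These are chain maps, and they commute strictly with the divergence operators and the wedge product.

The following elementary fact is used on both sides of the comparison.

\begin{lem}\label{lem:inv}
For any $a_1,\dots,a_{n-1}$, every $GL_n$-equivariant map
\[
\bigotimes_{i=1}^{n-1}\left(\mathrm{Sym}^{a_i}V^*\otimes V\right)\longrightarrow V^*\otimes\Lambda^nV^*
\]
is zero.
\end{lem}

\begin{proof}
By the first fundamental theorem of invariant theory, such a map is a linear combination of complete contractions. In each of them, the $n$ antisymmetrized vectors are inserted into $n-1$ symmetric tensors. Two are inserted into the same one, so the contraction vanishes.
\end{proof}

\subsection{A smoothing operator}\label{subsec:smoothing}

Let $\cK=\bigoplus_p\Omega^p\boxtimes\Omega^{n-p}$ on $Y\times Y$. A $\cK$-valued $(0,n)$-current is the kernel of an operator on $A^{\bullet,\bullet}(Y)$ preserving the bidegree. We use the same letter for a kernel and its operator. The identity operator is the current of the diagonal. It represents the image of the fundamental class in $\Ext^n(\cO_\diag,\cK)$ under $\cO\to\cO_\diag$. We construct a smooth representative whose jet along the diagonal is universal.

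Consider the Koszul complex $\C[\![z]\!]\otimes\Lambda(\zeta^1,\dots,\zeta^n)$, with differential $D_0=\sum z^i\,\partial/\partial\zeta^i$. It resolves the $\fn$-module $\C$. Hence there is a differential $D=\sum_{j\ge0}D_j$ on
\[
\mathrm{Kos}:=C^\bullet(\fn;\C[\![z]\!])\otimes\Lambda(\zeta)
\]
that makes it a resolution of $C^\bullet(\fn;\C)$ as a $\mathsf{dg}$ module over $C^\bullet(\fn;\C[\![z]\!])$, with $D(1)=0$. Here $D_j$ raises the cochain degree by $j$ and the $\zeta$-degree by $j-1$. The dual Koszul complex has cohomology only in degree $n$, and the fundamental class is invariant. So that class extends to a closed module map
\[
\delta\colon\mathrm{Kos}\to C^\bullet(\fn;\cK)
\]
of degree $n$, where $\cK$ also denotes the corresponding module over the formal disc.

Both $D$ and $\delta$ are obtained by induction on the cochain degree, using the standard contracting homotopies of the Koszul complex and its dual. They are therefore $GL_n$-equivariant. These homotopies preserve convergence of power series, and only cochain degrees $\le n$ survive the substitution of $\rho$. After substituting $\rho$ and \eqref{eq:normal}, we thus obtain a Dolbeault resolution of $\cO_\diag$ and a cocycle $\delta$ on an open neighbourhood of the diagonal. Neither depends on $\Omega$.

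Off the diagonal, let $\sigma_0=\sum g_{i\bar\jmath}\,\bar z^j\zeta^i/|z|^2$, acting by multiplication. Then $[D,\sigma_0]=1+N$, where $N$ commutes with $D$ and strictly raises the $\zeta$-degree. So $\sigma:=\sigma_0(1+N)^{-1}(1)$ satisfies $D\sigma=1$. Fix a compactly supported smooth function $\beta$ equal to $1$ near $0$, and put $\beta_\eps=\beta(|z|^2/\eps^2)$. Define
\[
1_\eps:=\beta_\eps+\db\beta_\eps\wedge\sigma,\qquad S_\eps:=\delta(1_\eps),\qquad P_\eps:=\pm\beta_\eps\,\delta(\sigma).
\]
The section $1_\eps$ is smooth, $D$-closed, compactly supported in our neighbourhood, and equal to $1$ near the diagonal. It represents the map $\cO\to\cO_\diag$.

\begin{lem}\label{lem:S}
The kernel $S_\eps$ is smooth and closed, and its jet along the diagonal is the universal form $\delta(1)$. The kernel $P_\eps$ is integrable. For one choice of its sign, $[\db,P_\eps]=1-S_\eps$.
\end{lem}

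\begin{proof}
The first statement is immediate, and so is the last away from the diagonal. Each application of $N$ raises the $\zeta$-degree by at least one and the order of the singularity by at most two. Since the $\zeta$-degree is at most $n$,
\[
\sigma=\pm\sigma_0(\db\sigma_0)^{n-1}+O(|z|^{2-2n}).
\]
So $\delta(\sigma)$ is the Bochner--Martinelli kernel, up to terms of order $|z|^{2-2n}$. It is integrable, and Stokes' theorem on the complement of a shrinking tube shows that its residue is the current of the diagonal.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Localization at a moving point}

For a formal disc over $R$, consider the category of perfect complexes on its spectrum that are supported at its centre $y$. This category is proper over $R$. It has the Calabi--Yau trace
\[
\HH_{-n}=H^n_y(\cO)\to R,\qquad a\mapsto\mathrm{Res}(a\,\Omega).
\]
Suppose the disc comes from $y\in Y_\dR(R)$. By excision, the category is then the full subcategory $\Perf_y(Y_R)\subset\Perf(Y_R)$, and its trace is the restriction of the Serre trace. Let $L_Y$ be the torus datum of $\Perf(Y)$.

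\begin{prop}\label{prop:loc}
The Hochschild complexes of these categories form a torus datum $L_\fB$ over $\fB$. For every $(Y,\Omega)$ there is a morphism of torus data over $Y_\dR$,
\[
i\colon f^*L_\fB\to L_Y\otimes\cO ,
\]
which on $(L,B,\kappa)$ is the map induced by $\Perf_y(Y_R)\subset\Perf(Y_R)$.
\end{prop}

\begin{proof}
A formal disc locally has sections, and any two agree modulo a nilpotent ideal. The structure sheaves of sections $y_0,\dots,y_k$ span a tame subcategory $\cA(y_0,\dots,y_k)$: modulo nilpotents, the cohomology of each morphism complex is an exterior algebra on $n$ generators. Each of these sheaves is a split-generator. So Lemma \ref{lem:nat} gives a diagram of torus data, indexed by tuples of sections, in which omitting a section induces an equivalence. The semi-simplicial set of all tuples in a non-empty set is contractible. The diagram therefore determines a single torus datum, naturally in the disc. These data glue to give $L_\fB$.

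Now let $E$ be a vector bundle that split-generates $\Perf(Y)$. For $y\in Y_\dR(R)$ we have inclusions of full subcategories of $\Perf(Y_R)$,
\[
\cA(y_0,\dots,y_k)\ \subset\ \cA(y_0,\dots,y_k,E)\ \supset\ \cA(E).
\]
All three are tame, because the morphism complexes between $E$ and $\cO_{y_j}$ are shifts of projective modules. The second inclusion induces an equivalence of torus data, and the datum of $\cA(E)$ is $L_Y\otimes R$. Inverting this equivalence gives $i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

\emph{Step 1: the underlying complexes.} The Hochschild--Kostant--Rosenberg map is natural, takes $B$ to $\partial$, and takes the shuffle product to the wedge product. It takes the involution induced by duality to $a^\vee=(-1)^pa$ on $\Omega^p$. Hochschild homology satisfies localization, so the same holds with supports (see \cite{Lod,Kel}). Thus
\[
L_\fB=\bigoplus_pL^{(p)}[p],\quad L^{(p)}:=H^n_y(\Omega^p),
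\qquad\quad L_Y=\bigoplus_pR\Gamma(Y,\Omega^p)[n+p],
\]
and $i$ is the map that forgets supports. We call $p$ the \emph{weight}. We model $L_Y$ by the Dolbeault complex of currents. Then $i$ sends a local cohomology class to the corresponding current supported at $y$. In this model it is strictly horizontal and commutes strictly with $\partial$.

The Mukai pairing is induced by the functor $(E_1,E_2)\mapsto R\Gamma(E_1^\vee\otimes E_2)$. Therefore
\begin{equation}\label{eq:mukai}
\kappa(a,b)=t(a^\vee\wedge b),
\end{equation}
where $t$ is the map on Hochschild complexes induced by $R\Gamma$. This holds for both $L_\fB$ and $L_Y$, compatibly with $i$. The component of $t$ of weight $n$ is the residue (respectively, the Serre trace), up to a universal sign.

\emph{Step 2: dualizing.} Pair polyvector fields with forms by contraction followed by the trace. By local duality, the dual of $L_\fB$ is $J$. By Serre duality, the dual of $L_Y$ is $\PV(Y)$. The transpose of $i$ takes a polyvector field to its Taylor expansion. By the formal Poincar\'e lemma, it follows that
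\[
i^*\colon L_Y^\vee\to\RHom_{Y_\dR}(f^*L_\fB,\cO)
\]
is an equivalence. In the same way, $(i\otimes i)^*$ is restriction from $Y\times Y$ to the formal neighbourhood of the diagonal. Proposition \ref{prop:loc} now gives a diagram, commuting up to specified homotopies:
\begin{equation}\label{eq:diagram}
\begin{CD}
\PV(Y\times Y)@>>>\widehat{\PV}@<{f^*}<<\cU(J^{(2)})\\
@V{\Delta^*}VV@V{\Delta^*}VV@V{\Delta^*}VV\\
\PV(Y)@=\PV(Y)@<{f^*}<<\cU(J).
\end{CD}
\end{equation}
The pairings $\kappa_Y$ and $\kappa_\fB$ are cocycles in the upper corners, with a specified homotopy between their images in $\widehat\PV$. The null-homotopies $w_Y$ and $w_\fB$ lie in the lower corners, and correspond under the homotopies just described.

We use the left square to replace its left-hand arrow by the composite through $\widehat\PV$, and transport $w_Y$ accordingly. As noted in \S\ref{subsec:defs}, this does not change the invariant.

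\emph{Step 3: weights.} The component of $\Delta$ from $L^{(p)}$ to $L^{(a)}\otimes L^{(b)}$ lies in
\[
\Ext^{a+b-p}_\fB\big(L^{(p)},L^{(a)}\otimes L^{(b)}\big).
\]
It is canonically zero if $a+b<p$, and it is a map of sheaves if $a+b=p$. By \eqref{eq:mukai}, the pairings and the homotopy between them vanish in total weight greater than $n$.

For the Hodge splitting we may take
\[
h=-\db^*G\,\partial ,
\]
because the K\"ahler identities give $[\db,h]=-\partial$, and $h$ kills harmonic forms. Both $B$ and $h$ raise the weight by one, and $x_v$ has weight $n-1$. So on inputs of this weight, $\Phi(B)$ and $\Phi(h)$ involve only the weight-preserving part of $\Delta$ and the weight $n$ part of $\kappa$. We discard the other components.

The weight-preserving part of $\Delta$ is a map of Harish-Chandra modules, so it is determined by its value on one formal disc over $\C$. There, property (c) and the Hochschild--Kostant--Rosenberg theorem for affine space identify its transpose with the wedge product of polyvector fields. Thus each vertical arrow in \eqref{eq:diagram} is restriction to the diagonal followed by the wedge product.

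\emph{Step 4: the pairing.} We claim that $\kappa_Y$ and $\kappa_\fB$ may be represented by $S_\eps$ and $\delta(1)$, \emph{with the zero homotopy between their images}. Here we use $\Omega$ to identify $\cK$ with the weight $n$ part of $\Lambda^\bullet T\boxtimes\Lambda^\bullet T$, in such a way that a smoothing operator $S$ corresponds to the pairing $(a,b)\mapsto t((Sa)^\vee\wedge b)$ on currents.

For a coherent sheaf $\mathcal{E}$ on $Y\times Y$, Serre duality identifies the dual of
\[
\bigoplus_pR\Gamma\big(Y\times Y,\ \mathcal{E}\otimes(\Omega^p\boxtimes\Omega^{n-p})\big)
\]
with a shift of $\RHom(\mathcal{E},\cK)$. Local duality gives the corresponding statement with supports in $(y,y)$, and forgetting supports is dual to completion. These identifications are natural in $\mathcal{E}$.

The wedge product in \eqref{eq:mukai} is induced by $\cO\to\cO_\diag$. So the two pairings, together with the homotopy between them, are pulled back along this map from a compatible system of maps $\cO_\diag\to\cK[n]$. This system consists of one map on $Y\times Y$, one on the formal neighbourhood of the diagonal, and one on the square of the universal disc. Each of them is the fundamental class, by the description of $t$ in Step 1.

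The sheaves $\mathcal{E}xt^j(\cO_\diag,\cK)$ vanish for $j<n$, so all three spaces of maps are discrete. The compatibility between the maps is therefore unique, and we may represent the system by any compatible cocycles. The cocycle $\delta$ of \S\ref{subsec:smoothing} is such a choice. Pulling it back along $1_\eps$, which equals $1$ near the diagonal, proves the claim.

\emph{Step 5: evaluation.} With these representatives everything commutes strictly. Hence the weight $n-1$ part of $w_Y$ is, up to a $\db$-exact form, the image of a universal form
\[
w_\fB\in\Hom_{SL_n}(\Lambda^{n-1}\fn,\Lambda^{n-1}V).
\]
The leading term of $u\nabla_v$ is $\iota_\nu$, so $x_v=-\iota_\nu\one$. This form is harmonic, because $\one$ is a constant multiple of the parallel form $\Omega$. Thus $hx_v=0$.

By Step 3, $\Delta x_v$ is a current supported on the diagonal. With respect to the pairing \eqref{eq:mukai}, it is the kernel of the bundle map $x_v\cdot=-\iota_\nu$. (This is a pointwise identity. Its signs can be read off on an abelian variety, where it is the formula $(\xi\cap\one)\cdot y=\xi\cap y$ for constant forms.) As in \eqref{eq:frob}, we obtain
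\[
\kappa(h\otimes1)\Delta x_v=(-1)^n\Str\big(S_\eps\,h\,(-\iota_\nu)\big).
\]
Substituting into \eqref{eq:def},
\begin{equation}\label{eq:almost}
\bF^H(v)=(f^*w_\fB)(x_v)-\frac{(-1)^n}{2}\Str\left(S_\eps\,\db^*G\,\partial\,\iota_\nu\right).
\end{equation}

\emph{Step 6: the local term vanishes.} We have $\Lambda^{n-1}V\cong V^*$ as representations of $SL_n$. Decompose $w_\fB$ under the centre of $GL_n$ as a finite sum $\sum_mw_m$, where
\[
w_m\colon\Lambda^{n-1}\fn\to V^*\otimes(\Lambda^nV^*)^{\otimes m}
\]
is $GL_n$-equivariant. The contribution of $w_m$ to \eqref{eq:almost} is a constant multiple of
\[
\int_Y\big(\nu\,\lrcorner\,w_m(\rho,\dots,\rho)\big)\,\Omega^{1-m}.
\]
Now \eqref{eq:almost} holds with $c\,\Omega$ in place of $\Omega$, for every $c\in\C^*$, and its other two terms do not depend on $c$. So the terms with $m\ne1$ contribute zero. Finally $w_1=0$, by Lemma \ref{lem:inv} and complete reducibility. \qed

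\subsection{Comparison with the heat kernel}

Let $K_\eps=e^{-\eps^2\square}$, and abbreviate $\Theta:=\db^*G\,\partial\,\iota_\nu$.

\begin{lem}\label{lem:heat}
The number $\Str(S_\eps\Theta)$ is independent of $\eps$, and
\[
\Str(K_\eps\Theta)=\Str(S_\eps\Theta)+O(\eps^2).
\]
\end{lem}

\begin{proof}
Since $\db\nu=0$, we have $[\db,\Theta]=\partial\iota_\nu$. So for every odd smoothing operator $U$,
\begin{equation}\label{eq:local}
\Str\big([\db,U]\,\Theta\big)=\Str(U\partial\iota_\nu)=\Str(\iota_\nu U\partial).
\end{equation}
The right side depends only on the $1$-jet of $U$ along the diagonal. The kernel $P_{\eps'}-P_\eps$ is smooth and vanishes near the diagonal. Taking it for $U$, and using Lemma \ref{lem:S}, proves the first assertion.

For the second, put $P'_\eps=\int_0^{\eps^2}\db^*e^{-t\square}\,dt$, so that $[\db,P_\eps']=1-K_\eps$. The operator
\[
U_\eps:=S_\eps P'_\eps-P_\eps K_\eps
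\]
is smoothing, and $[\db,U_\eps]=S_\eps-K_\eps$. By \eqref{eq:local},
\[
\Str\big((S_\eps-K_\eps)\Theta\big)=\int_Y\nu\,\lrcorner\,\alpha_\eps .
\]
Here $\alpha_\eps$ is a $(0,n-1)$-form with values in $T^*\otimes\Lambda^nT^*$, obtained by a contraction from the restriction of the kernel of $U_\eps\partial$ to the diagonal. We will show that $\alpha_\eps=O(\eps^2)$.

Fix a point, and choose normal coordinates $y$ centred there, in which the potential is
\[
|y|^2+\sum_{a,b\ge2}\varphi_{a,b},
\]
with $\varphi_{a,b}$ homogeneous of degree $a$ in $y$ and $b$ in $\bar y$. Rescaling the coordinates and the metric turns $S_\eps,P_\eps,K_\eps,P'_\eps$ into $S_1,P_1,K_1,P_1'$ for the potential $|y|^2+\sum\eps^{a+b-2}\varphi_{a,b}$. This potential depends smoothly on $\eps$, and is flat at $\eps=0$. The kernels $S_1$ and $P_1$ have bounded support and depend smoothly on $\eps$. By the usual localization of the heat kernel \cite[Chapter 2]{BGV}, it follows that $\alpha_\eps$ has an asymptotic expansion, uniformly on $Y$. It is computed by expanding all four kernels formally in the $\varphi_{a,b}$.

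The value of this expansion at the origin is $U(n)$-equivariant. The tensor $\alpha_\eps$ has $n+1$ holomorphic and $n-1$ antiholomorphic lower indices. So a monomial $\prod_i\varphi_{a_i,b_i}$ can occur only if $\sum_i(a_i-b_i)=2$. It then occurs with the power of $\eps$ equal to
\begin{equation}\label{eq:exponent}
\sum_i(a_i+b_i-2)-2n=2\sum_i(b_i-1)-2(n-1).
\end{equation}

We now keep track of the antiholomorphic differentials. Trivialize $\Omega^\bullet$ by the coordinates. Call a kernel on $\C^n\times\C^n$ \emph{admissible} if each matrix entry is a finite sum of terms
\[
k(y-y')\;(d\bar y-d\bar y')^I\;f_1(y)\cdots f_l(y)\;\db f_{l+1}(y)\wedge\dots\wedge\db f_m(y).
\]
Here $k$ is a rapidly decreasing distribution independent of the $\varphi_{a,b}$, and each $f_j$ is a partial derivative, of any order and type, of some $\varphi_{a,b}$.

Admissible kernels are closed under $\db$. They are also closed under composition. To see this, let $y''$ be the middle variable. Expand the polynomials $f(y'')$ and $\db f(y'')$ about $y$, which introduces only powers of $y''-y$, of its conjugate, and of $d\bar y''-d\bar y$. Then integrate over $y''-y$.

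Every Taylor coefficient of each of the following is admissible:
\begin{itemize}
\item the operator $\partial$, which has constant coefficients;
\item the operator $\db^*=-g^{j\bar k}\iota_{\bar k}(\partial_j+\Gamma_j)$, which involves no exterior multiplication by $d\bar y$, and hence also $\square=[\db,\db^*]$;
\item $K_1$ and $P'_1$, by Duhamel's formula, because the flat heat kernel is a Gaussian times $(d\bar y-d\bar y')^n$;
\item $S_1$ and $P_1$. These are built from $g(y)$, $z$, $\bar z$, their $\db$-derivatives, the Jacobian $\partial z/\partial y'$, and $\rho$. By \eqref{eq:normal}, $z$ is a power series in $y'-y$ whose coefficients are series in the $f(y)$. The $\rho_k$ are linear combinations of the $\db f(y)$, with coefficients of the same kind.
\end{itemize}
Therefore the Taylor coefficients of $U_1\partial$ are admissible. Their distributions $k$ are smooth, since each summand of $U_1$ has a smoothing factor.

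On the diagonal the terms with $I\neq\emptyset$ vanish. So every monomial of $\alpha_\eps$ contains $n-1$ factors of the form $\db f(0)$. Since every $b_i\ge2$, the exponent \eqref{eq:exponent} is non-negative. It is zero only when there are no other factors and every $b_i=2$.

The constant term of $\alpha_\eps$ is therefore a polynomial of degree $n-1$ in the $(0,1)$-forms $\db\varphi_{a,2}$. These take values in $\mathrm{Sym}^aV^*\otimes\overline V{}^*$, which is $\mathrm{Sym}^aV^*\otimes V$ as a representation of $U(n)$. After averaging, we may take the polynomial to be $U(n)$-equivariant, and hence $GL_n$-equivariant. It vanishes by Lemma \ref{lem:inv}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:an}}\label{subsec:var}

Choose a holomorphic arc in $M$ tangent to $v$, with coordinate $\lambda$. To first order, the family over it has a smooth trivialization in which the Ricci-flat K\"ahler form is constant and the Beltrami differential is $\lambda\nu$ (see \cite{Sch}).

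The map $e^{\lambda\iota_\nu}$ carries the Hodge filtration on forms for $\lambda=0$ to the one for $\lambda$. On the graded pieces it is an isometry to first order, because the variation of the Riemannian metric has type $(2,0)+(0,2)$. It identifies the Dolbeault operator at $\lambda$ with $\db+\lambda[\partial,\iota_\nu]+O(|\lambda|^2)$. The adjoint of this operator depends on $\bar\lambda$ to first order. Hence
\[
\partial_\lambda\square=[\db^*,\Lambda],\qquad \Lambda:=[\partial,\iota_\nu].
\]

Let $p$ and $q$ also denote the degree operators. The Hodge numbers are constant, so
\[
\partial_v\log\tau=\frac{d}{ds}\Big|_{s=0}\ s\,\Str\big(pq\,[\db^*,\Lambda]\,G^{s+1}\big).
\]
The operators $\partial$, $\db^*$, $p$ and $q$ commute with $G$. We also have $[q,\db^*]=-\db^*$, $[p,\partial]=\partial$ and $[\partial,\db^*]=0$. For $\mathrm{Re}\,s$ large, two applications of the cyclicity of the supertrace give
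\[
\Str\big(pq\,[\db^*,\Lambda]\,G^{s+1}\big)
=-\Str\big(p\,\db^*\Lambda\,G^{s+1}\big)
=-\Str(\Theta\,G^s).
\]

Now
\[
\Str(\Theta\,G^s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\Str\big(e^{-t\square}\Theta\big)\,dt .
\]
The supertrace in the integrand decays exponentially as $t\to\infty$, because the image of $\Theta$ is orthogonal to the harmonic forms. As $t\to0$ it equals $\Str(S_\eps\Theta)+O(t)$, by Lemma \ref{lem:heat}. So $\Str(\Theta G^s)$ is holomorphic at $s=0$, with value $\Str(S_\eps\Theta)$. Therefore $\partial_v\log\tau=-\Str(S_\eps\Theta)$. \qed

\section{Mirror symmetry and the holomorphic limit}\label{sec:mirror}

\subsection{The monodromy splitting}

By a theorem of Tu \cite{Tu}, conjectured in \cite{GPS}, the Hochschild--Kostant--Rosenberg map twisted by $\mathrm{td}^{1/2}$ takes the Getzler--Gauss--Manin connection to the Gauss--Manin connection. The Todd class is a flat sum of classes of type $(k,k)$, so multiplication by it preserves the connection and both of the splittings $H$ and $W$. We may therefore ignore the twist.

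\begin{prop}\label{prop:limit}
In the setting of \S\ref{subsec:bcov}, we have $\bF^W=dF_1^B$ near the puncture.
\end{prop}

\begin{proof}
In the trivialization given by a splitting $s$, write
\[
\nabla_v=u^{-1}\iota_\nu+\nabla^s_v+O(u).
\]
Then $\nabla^s$ is a $(1,0)$-connection on each $H^{p,q}$. For $s=H$ it is the Chern connection of the $L^2$ metric. For $s=W$ it is the connection for which the $e_{p,q}$ are flat. So the difference $C:=\nabla^W_v-\nabla^H_v$ satisfies
\[
\mathrm{Tr}\big(C|_{H^{p,q}}\big)=-\partial_v\log\|e_{p,q}\|^2 .
\]

Both splittings preserve the cohomological degree. Hence $W=H\circ(1+ur+\cdots)$, where $r$ has bidegree $(1,-1)$. Conjugating $\nabla_v$ gives $C=-[r,\iota_\nu]$. In \eqref{eq:change}, only the part of $x_v\cdot$ of bidegree $(-1,1)$ contributes to the trace, and this part is $-\iota_\nu$. Since $[p,r]=r$,
\[
\Str_L\big(r\circ(x_v\cdot)\big)=\Str_L(p\,C)
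=-(-1)^n\sum_{p,q}(-1)^{p+q}p\;\partial_v\log\|e_{p,q}\|^2 .
\]
Since $r\one=0$, we have $rx_v=C\one$, and so
\[
\Str_L\big((rx_v)\cdot\big)=-(-1)^n\chi\;\partial_v\log\|e_{n,0}\|^2 .
\]
Substituting these two formulae and Theorem \ref{thm:main} into \eqref{eq:change} gives \eqref{eq:F1B}.
\end{proof}

\begin{rmk}
For the elliptic curve $\C/(\Z+t\Z)$, the torsion is a constant multiple of $\mathrm{Im}\,t\cdot|\eta(t)|^4$, and $e_{1,0}=dz$. With $Q=e^{2\pi it}$ we obtain $\bF^W=-d\log\eta=-\frac1{24}E_2\,dQ/Q$, in agreement with \cite{CT20}.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:hms}}

After shrinking $M$, choose a cyclic model and a splitting $s$ algebraically over $M$. Formula \eqref{eq:def} commutes with base change. So $\bF^s$ is an algebraic one-form, whose values are the invariants of the fibres, and whose Laurent expansion at the puncture is the invariant of $\Perf(\widehat\cY)$.

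The Gauss--Manin connection has regular singularities. The splitting $W$ is therefore meromorphic at the puncture, and its Laurent expansion is the monodromy splitting of $\Perf(\widehat\cY)$. By \eqref{eq:change} and Proposition \ref{prop:limit}, $\bF^W(\Perf(\widehat\cY))$ is the Laurent expansion of $dF_1^B$.

A Morita equivalence respects the Getzler--Gauss--Manin connection \cite{She20}, and hence the splitting $W$. It respects the Calabi--Yau structures up to a scalar, since $\HH_{-n}$ has rank one. It respects $\langle-\rangle_{1,1}$ by \cite[Theorem 1.1]{AT}. So it identifies $\bF^W(\cF(X))$ with $\psi^*\bF^W(\Perf(\widehat\cY))$. \qed

\subsection{Proof of Theorem \ref{thm:quintic}}

Let $\cY$ be the mirror family: a projective crepant resolution of the quotient of the Dwork pencil of degree $N$ by $(\Z/N)^{N-2}$, as in \cite{EFM22}. We use three known results.
\begin{enumerate}
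\item By \cite[Theorem 1.8]{She15}, $\cF(X_N)$ is Morita equivalent to the equivariant derived category of the Dwork pencil near its maximally unipotent point, pulled back along a map $\psi$. This map is the classical mirror map, given by the canonical coordinate. That was deduced in \cite[\S1.10, \S3.4]{GPS} from hypotheses since established in \cite{GS,Tu}; see also \cite{GHHPS}.

\item The equivariant derived category is equivalent to the derived category of $\widehat\cY$. This is \cite{BKR} for $N=5$. In general it is the equivalence between anticanonical hypersurfaces in two crepant toric models \cite{FK}. (An algebraic extension of the ground field does not affect the identity to be proved.)

\item The main theorem of \cite{EFM22}, which builds on \cite{Zin}, and on \cite{FLY} for the quintic, computes the torsion of $\cY$. Let $\tilde\eta_k\in H^{n-k,k}$, for $0\le k\le n$, be the $\nabla^W$-flat generators of the Hodge bundles of the subvariation generated by the volume form. Then, in the canonical coordinate $Q$,
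\[
\tau=\mathrm{const}\cdot\left|\exp\big((-1)^nF_1^A(Q)\big)\right|^4\,
\|\tilde\eta_0\|^{\chi/6}\prod_{k=0}^n\|\tilde\eta_k\|^{-2(-1)^n(n-k)} .
\]
The rest of the cohomology has types $(p,p)$. It is unitarily flat, and contributes nothing to \eqref{eq:F1B}.
\end{enumerate}
By (1) and (2), $X_N$ and $\widehat\cY$ are homologically mirror, with the classical mirror map. Substituting (3) into \eqref{eq:F1B} gives $\psi^*dF_1^B=dF_1^A$. The result now follows from Theorem \ref{thm:hms}. For the quintic, the displayed coefficients come from $\int c_2\cup[\omega]=50$, $N_{1,1}=2875/12$ and $N_{1,2}=407125/8$. \qed

\end{document}
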